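\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Stab}{\operatorname{Stab}}
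\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ab}{\mathrm{ab}}

\title[Arboreal representations with a wandering critical point]{Arboreal representations for rational maps with a wandering critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Juul, Krieger, Looper, Manes, Thompson and Walton used the $abc$-Conjecture and Vojta's Conjecture to decide which quadratic and cubic polynomials have arboreal representations of finite index. Under the same conjectures we decide, for every rational map over a number field that is not post-critically finite, when the image has finite index in the generic iterated Galois group. The degree and the critical orbit relations are arbitrary. For polynomials the criterion is eventual stability together with an explicit multiplicative condition, which is empty in prime degree. A family of quartics shows unconditionally that this condition cannot be omitted, and answers a question of Bridy, Doyle, Ghioca, Hsia and Tucker in the negative.
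\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with algebraic closure $k$, and let $f\in K(z)$ have degree $d\ge2$. We write $f^n$ for the $n$-fold composite of $f$. A point \emph{wanders} if its forward orbit is infinite. It is \emph{postcritical} if it equals $f^n(\gamma)$ for some critical point $\gamma$ and some $n\ge1$. The map $f$ is \emph{post-critically finite} (PCF) if none of its critical points wanders.

Throughout, $\alpha\in\PP^1(K)$ is a point that is not postcritical. The sets $f^{-n}(\alpha)$ are then the levels of a $d$-ary rooted tree on which $\Gal(k/K)$ acts. We denote the image of this \emph{arboreal representation} by $G=G(f,\alpha)$. The pair $(f,\alpha)$ is \emph{eventually stable} if the number of Galois orbits on $f^{-n}(\alpha)$ is bounded.

A transcendental base point $t$ gives a tree $T$ with levels $T_n=f^{-n}(t)$, and the \emph{generic groups}
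\[
A=\Gal(K(T)/K(t))\ \supseteq\ \Gamma=\Gal(k(T)/k(t)).
\]
Fix a place of $k(T)$ over $t=\alpha$, written $u\mapsto u(\alpha)$. It identifies the two trees, and it identifies $G$ with a decomposition group in $A$. Thus $G\subseteq A\subseteq\Aut(T)$ and $[A:G]=[\Gamma:G\cap\Gamma]$.

Motivated by a conjecture of Jones \cite[Conjecture 3.11]{Jones}, Juul, Krieger, Looper, Manes, Thompson and Walton \cite{JKLMTW} proved the following. The cubic case was found independently by Bridy and Tucker \cite{BT}.

\begin{thm}[\cite{JKLMTW}]\label{thm:old}
Assume the $abc$-Conjecture and Vojta's Conjecture. For a polynomial $f$ of degree $2$ or $3$, the index $[\Aut(T):G]$ is infinite exactly when $f$ is PCF, or $(f,\alpha)$ is not eventually stable, or $d=3$ and the finite critical points satisfy $f^r(\gamma_1)=f^r(\gamma_2)$ for some $r\ge0$.
\end{thm}

Critical orbit relations can make $A$ itself small, and then a comparison with $\Aut(T)$ says nothing about how large $G$ is. The analogue of Serre's open image theorem should compare $G$ with $A$. Bridy and Tucker suggested such a theorem for all non-PCF cubic polynomials \cite[\S1]{BT}. For $\PP^1$, the general problem was posed as follows.

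\begin{question}[{\cite[Question 1.1]{BDGHT}}]\label{q}
Is $[A:G]$ finite, unless $\alpha$ lies on a proper subvariety invariant under a non-identity map that commutes with an iterate of $f$?
\end{question}

Unicritical polynomials of prime power degree are treated in \cite{BDGHT2}, mainly over function fields. For maps with colliding critical points, the generic groups have been computed in several families \cite{Pink,BD,BDN,Juul}, and \cite{BD,BDN} give level-by-level criteria for $G$ to be as large as possible. Zhu \cite{Zhu} showed that $\Gamma$ is of finite type for polynomials all of whose finite critical points wander. We prove an open image theorem for all non-PCF maps.

\begin{thm}\label{thm:main}
Assume the $abc$-Conjecture for number fields and Vojta's Conjecture for blowups of $\PP^1\times\PP^1$. Let $f\in K(z)$ have degree at least $2$ and not be PCF. Then $[A:G]=\infty$ exactly when at least one of these conditions is met:
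\begin{enumerate}
\item $(f,\alpha)$ is not eventually stable;
\item $(\alpha,\alpha)$ lies on an irreducible curve, other than the diagonal, that is periodic under $f\times f$;
\item for some prime $\ell$ and some open subgroup $U\subseteq\Gamma$, there is a continuous surjection $U\to\ZZ_\ell$ that vanishes on $G\cap U$.
\end{enumerate}
Condition \textup{(2)} forces $\alpha$ to be preperiodic, and \textup{(3)} forces $f$ to have a periodic critical point. If \textup{(1)} and \textup{(2)} fail, then $G$ contains a closed normal subgroup of $\Gamma$ with virtually nilpotent quotient.
\end{thm}

\begin{remark}\label{rem}
The proof that each condition gives infinite index is unconditional. Vojta's Conjecture is not needed if all wandering critical points lie in one grand orbit.
\end{remark}

For polynomials we determine exactly when (3) occurs. After a finite extension of $K$ and a conjugation, a polynomial may be taken monic.

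\begin{defn}
For a polynomial $f$ and a prime $\ell$, let $\Sigma_\ell$ be the set of periodic points $p\in k$ such that some iterate has a decomposition $f^n=\phi\circ z^\ell\circ\psi$ in $k[z]$ with $\psi(p)=0$.
\end{defn}

The cycle of such a point contains a critical point, so $\Sigma_\ell$ is finite. It is empty unless $\ell\mid d$.

\begin{thm}\label{thm:poly}
Assume the same conjectures, and let $f\in K[z]$ be monic and not PCF. Then $[A:G]=\infty$ exactly when at least one of these conditions is met:
\begin{enumerate}
\item $(f,\alpha)$ is not eventually stable;
\item for some $\ell$ and $n$ there is a nonconstant function
\[
u=\prod_{x\in T_n}\prod_{p\in\Sigma_\ell}(x-p)^{a_{x,p}},\qquad a_{x,p}\in\ZZ,
\]
whose value $u(\alpha)$ is a root of unity.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:clean}
Assume the same conjectures, and suppose $f$ is not PCF. In each of the following cases, $[A:G]$ is finite if and only if $(f,\alpha)$ is eventually stable:
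\begin{enumerate}
\item $f$ is an indecomposable polynomial, for instance one of prime degree;
\item $f$ is a polynomial with no finite periodic critical point;
\item $f$ has no periodic critical point and $\alpha$ wanders.
\end{enumerate}
\end{cor}

The finite index assertions of Theorem \ref{thm:old} are the special case of Corollary \ref{cor:clean}(1) in which $d\le3$ and $A=\Aut(T)$; see Section \ref{sec:cubic}. The multiplicative obstruction already occurs in degree $4$, where it gives an unconditional negative answer to Question \ref{q}.

\begin{thm}\label{thm:family}
Let $K=\QQ$, $\alpha=-1$ and $f=z^4+cz^2$, where $c$ is a positive multiple of $4$. Then $f$ is not PCF and every $f^n(z)-\alpha$ is irreducible. The point $\alpha$ wanders under every nonconstant, non-identity rational map that commutes with an iterate of $f$. Nevertheless $[A:G]=\infty$.
\end{thm}

As in \cite{GNT,JKLMTW,BT}, elements of $G$ come from primitive prime divisors of critical orbits. Those papers need only a few such primes at each level, because a transitive subgroup of $S_2$ or $S_3$ that contains a transposition is the whole group. Nothing similar holds for a general $\Gamma$. We instead use equidistribution of small points on an auxiliary curve to show that \emph{every} conjugate of a geometric inertia group, modulo a fixed open subgroup, is realized by some prime. A structure theorem for $\Gamma$ shows that this is enough.

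Like Theorem \ref{thm:old}, our finite index results are conditional and keep eventual stability in the criterion. Jones and Levy \cite{JL} conjectured that eventual stability holds whenever $\alpha$ is not periodic. The counterexample in \cite{TZ} is PCF, and we do not settle the conjecture for non-PCF maps. We do not treat PCF maps, and we make condition (3) explicit only for polynomials.

\section{The generic group}\label{sec:generic}

From now on $f$ is not PCF. This section is unconditional. Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological. Several devices used here also appear in Peng's work on PCF maps \cite{Peng}: an orbifold count, the closure of a normal subgroup under sections, and the commutator argument for subdirect products.

For a vertex $x\in T$, let $L[x]$ be the field generated over $k$ by $x$ and its iterated preimages, and put $\Gamma[x]=\Gal(L[x]/k(x))$. There is a $k$-isomorphism $L[t]\to L[x]$ with $t\mapsto x$, unique up to $\Gamma$. So any conjugation-invariant object $H$ attached to $\Gamma$, such as a normal subgroup, has a well-defined copy $H[x]$. Restriction $g\mapsto g|_x$ maps $\Stab_\Gamma(x)$ onto $\Gamma[x]$. The pointwise stabilizer $\St(n)$ of $T_n$ in $\Gamma$ embeds in $\prod_{x\in T_n}\Gamma[x]$. We give the space $\partial T$ of ends its uniform probability measure.

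Let $P$ be the set of postcritical points. The order of inertia over $t=p$ in $\Gamma/\St(n)$ is the least common multiple of the local degrees of $f^n$ on $f^{-n}(p)$. Hence \emph{the inertia groups in $\Gamma$ over $p$ are finite unless $p$ lies in a cycle containing a critical point.}

Suppose that the wandering critical points lie in $s$ grand orbits. In the $i$-th one, choose a point $q_i$ in the strict forward orbit of each of its critical points. Put $q_{i,n}=f^n(q_i)$ and
\[
P_n=P\setminus\{q_{i,j}:1\le i\le s,\ j\ge n\}.
\]
Each $P_n$ is finite. A critical point can reach $q_{i,n+j}$ only once, and only by way of $q_i$. Therefore, for $n,j\ge0$,
\begin{equation}\label{eq:tail}
f^n\text{ is unramified over }q_{i,n+j},\qquad f^{-n}(q_{i,n+j})\cap P=\{q_{i,j}\}.
\end{equation}
In particular $f(P_n)\subseteq P_{n+1}$. Let $N_n$ be the normal subgroup of $\Gamma$ generated by all inertia groups over $P\setminus P_n$, and put $N=N_0$. The group $\Gamma/N_n$ is finitely generated, since it is a quotient of $\pi_1(\PP^1_k\setminus P_n)$. Choosing $q_{i,n}$ in place of $q_i$ turns $N$ into $N_n$, so whatever we prove for $N$ holds for every $N_n$.

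\begin{lemma}\label{lem:product}
For $n,j\ge0$ we have $N_{n+j}=\prod_{x\in T_n}N_j[x]$.
\end{lemma}

\begin{proof}
Consider a place of $L[t]$ over $t=q_{i,n+m}$, where $m\ge j$. By \eqref{eq:tail}, its inertia group $I$ lies in $\St(n)$. Moreover, exactly one $x\in T_n$ specializes to a postcritical point, namely $q_{i,m}$. So $I$ is an inertia group over $x=q_{i,m}$ in the factor $\Gamma[x]$, and is trivial in the other factors. Every such inertia group arises, because places of $L[x]$ extend to $L[t]$.
\end{proof}

\begin{lemma}\label{lem:orbifold}
There is a constant $c(f)$ with the following property. Let $F/k(t)$ be a finite Galois extension, and choose $x_n\in T_n$ for each $n$. If the number of branch points of $F(x_n)/k(x_n)$ is bounded, then $F$ has genus $0$ and $[F:k(t)]\le c(f)$. If in addition $f$ is a polynomial and $F$ is unramified over $\infty$, then $F=k(t)$.
\end{lemma}

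\begin{proof}
For $p\in\PP^1(k)$, let $\delta(p)$ be the limit of the nondecreasing sequence $1-d^{-n}\#f^{-n}(p)$. Riemann--Hurwitz gives $\sum_p\delta(p)\le2$. Since $\delta$ is positive on the infinite set $P$, its sum over the points with $\delta(p)\ge1/2$ equals $2-\eta$ for some $\eta>0$.

Let $\nu(p)$ be the ramification index of $F$ over $p$. If $z\in f^{-n}(p)$ is not a branch point of $F(x_n)/k(x_n)$, then $\nu(p)$ divides the local degree of $f^n$ at $z$. Hence $\#f^{-n}(p)\le d^n/\nu(p)+O(1)$, and so $\delta(p)\ge1-1/\nu(p)$. If $F$ has genus $g$, we obtain
\[
2+\frac{2g-2}{[F:k(t)]}=\sum_p\Bigl(1-\frac1{\nu(p)}\Bigr)\le2-\eta .
\]
Thus $g=0$ and $[F:k(t)]\le2/\eta$. In the last case $\delta(\infty)=1$ and $\nu(\infty)=1$. The bound then improves to $1-\eta$, which gives $[F:k(t)]<2$.
\end{proof}

\begin{prop}\label{prop:structure}
\begin{enumerate}
\item[(a)] $N$ has a finite number $r$ of orbits on $\partial T$. Each is open and has measure $1/r$.
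\item[(b)] There is an open normal subgroup $\Gamma^\circ\supseteq N$ of $\Gamma$, with fixed field of genus $0$, such that $\Stab_N(x)|_x=\Gamma^\circ[x]$ for all $x$ of large level. If $f$ is a polynomial, then $\Gamma^\circ=\Gamma$.
\item[(c)] $\Gamma/N$ has an open nilpotent subgroup.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $M$ be the fixed field of $N$, let $(x_n)$ be an end, and put $F_n=M\cap k(x_n)$. The number of $N$-orbits on $T_n$ is $[F_n:k(t)]$. Choose $m$ such that $f^m$ is ramified over $q_1$. Since $M$ is unramified there, some place of $F_m$ over $q_1$ ramifies in $k(x_m)$. For $n\ge m$ it splits into $[F_n:F_m]$ places of $F_n$. The fields $F_n$ and $k(x_m)$ are linearly disjoint over $F_m$, because $M/F_m$ is Galois. So all these places ramify in $F_n(x_m)$. But $F_n(x_m)/F_n$ is an extension of degree at most $d^m$ between subfields of $k(x_n)$, and Riemann--Hurwitz gives $[F_n:F_m]\le2d^m$. Hence $N$ has finitely many orbits on $\partial T$. They are closed, and $\Gamma$ permutes them transitively.

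(b) Define normal subgroups $N^{(n)}$ of $\Gamma$ by $\Stab_N(x)|_x=N^{(n)}[x]$ for $x\in T_n$. They increase with $n$ by Lemma \ref{lem:product}. By (a), they are transitive on every level once $n$ is large. Let $\Gamma^\circ$ be the closure of their union. For $x\in T_1$ we have $\Stab_{N^{(n)}}(x)|_x=N^{(n+1)}[x]$, and hence $\Stab_{\Gamma^\circ}(x)|_x=\Gamma^\circ[x]$. Using transitivity, we get a surjection
\[
\Gamma/\Gamma^\circ\cong\Stab_\Gamma(x)/\Stab_{\Gamma^\circ}(x)\longrightarrow\Gamma[x]/\Gamma^\circ[x]\cong\Gamma/\Gamma^\circ .
\]
A surjective endomorphism of a finitely generated profinite group is an automorphism. So if $F$ is the fixed field of an open characteristic subgroup of $\Gamma/\Gamma^\circ$, then the compositum $F(x)$ equals the copy $F[x]$. By induction this holds for all $x\in T$, and Lemma \ref{lem:orbifold} applies to $F$. Open characteristic subgroups form a basis of neighborhoods of $1$, so $\Gamma^\circ$ is open and its fixed field has genus $0$.

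If $f$ is a polynomial, the ramification index $\nu$ of this field over $\infty$ divides a power of $d$. By Abhyankar's lemma and $F(x)=F[x]$, we also have $\nu=\nu/\gcd(\nu,d)$. So $\nu=1$, and Lemma \ref{lem:orbifold} gives $\Gamma^\circ=\Gamma$.

The group $\Gamma^\circ/N$ is finitely generated, and its finite simple quotients have order at most $d!$. It therefore has finitely many maximal open normal subgroups. If every $N^{(n)}$ were proper in $\Gamma^\circ$, one of these subgroups would contain all the $N^{(n)}/N$, contrary to density. Thus $N^{(n)}=\Gamma^\circ$ for large $n$.

(c) Fix such an $n$ and put $X=N\cap\St(n)$. Then $X|_x$ is open in $\Gamma[x]$ for each $x\in T_n$. Hence
\[
Y=\{g\in\St(n):g|_x\in X|_x\text{ for all }x\in T_n\}
\]
is open in $\Gamma$. Take $d^n$ elements $y_x\in Y$, indexed by $x\in T_n$. After changing them modulo $X$, we may assume that $y_x|_x=1$. Their iterated commutator is then trivial in every factor. So $Y/X=Y/(Y\cap N)$ is nilpotent.
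\end{proof}

We next study the characters that appear in condition (3). Fix a prime $\ell$ and put
\[
V=\varinjlim_U\Hom(U,\QQ_\ell),\qquad W=V^{\Gamma^\circ}=\Hom(\Gamma^\circ,\QQ_\ell),
\]
where $U$ runs over the open subgroups of $\Gamma$. The last equality follows from restriction and corestriction. The map $g\mapsto g|_x$ embeds $V[x]$ in $V$, and we put $\cE=\sum_{x\in T}W[x]$.

Let $\g_n$ be the Lie algebra of the $\ell$-Sylow subgroup of an open nilpotent subgroup of $\Gamma/N_n$. It is a finite-dimensional nilpotent Lie algebra over $\QQ_\ell$, and $\Gamma$ acts on its lower central factors through a finite group. The dual $V_n$ of $\g_n^{\ab}$ is a subspace of $V$. Since $N_n$ is generated by finite groups and $N_n\subseteq\St(n)$, we have $W\subseteq V_0$ and $V=\bigcup V_n$. There is a surjection $\g_n\to\g_0$, and Lemma \ref{lem:product} gives an embedding
\[
\g_n\hookrightarrow\bigoplus_{x\in T_n}\g_0[x],\qquad y\mapsto(y|_x)_x .
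\]

Suppose that $\g_0\ne0$ has nilpotency class $c$, and let $\gamma_c\g_0$ be the last nonzero term of its lower central series. A \emph{bracket form} is a form $\omega(y_1,\dots,y_c)=\rho([y_1,\dots,y_c])$, where $\rho$ is a linear form on $\gamma_c\g_0$. It is an element of $V_0^{\otimes c}$.

\begin{lemma}\label{lem:bracket}
For all large $n$, every bracket form $\omega$ has the following properties.
\begin{enumerate}
\item[(a)] $\omega=\sum_{x\in T_n}\omega_x$, where $\omega_x$ is a $\Gamma^\circ[x]$-invariant bracket form on $\g_0[x]$, and $N$ permutes the $\omega_x$.
\item[(b)] $\omega\in\cE^{\otimes c}$.
\item[(c)] If $\omega\ne0$, then some $\omega_x$ is nonzero on the $\Gamma^\circ[x]$-invariant vectors of $\g_0^{\ab}[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pull $\rho$ back to an $N$-invariant linear form on $\gamma_c\g_n\subseteq\bigoplus_x\gamma_c\g_0[x]$. The group $N$ acts on this direct sum through a finite quotient. By averaging, the form extends to an $N$-invariant form $(\rho_x)_x$ on the direct sum. Proposition \ref{prop:structure}(b) now gives (a).

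For $y\in\g_n^{\ab}$, let $\bar y$ be its average under $N$. Each $\bar y|_x\in\g_0^{\ab}[x]$ is $\Gamma^\circ[x]$-invariant. Since $N$ acts trivially on $\g_0$,
\[
\omega(y_1,\dots,y_c)=\omega(\bar y_1,\dots,\bar y_c)=\sum_{x\in T_n}\omega_x(\bar y_1|_x,\dots,\bar y_c|_x).
\]
This proves (c). If the $\Gamma$-stable space $\sum_{x\in T_n}W[x]$ annihilates $y_j$, then it annihilates $\bar y_j$. The invariant vectors $\bar y_j|_x$ then vanish, and so does $\omega(y_1,\dots,y_c)$. This proves (b).
\end{proof}

\begin{cor}\label{cor:noperiodic}
If $f$ has no periodic critical point, then $V=0$.
\end{cor}

\begin{proof}
If $V\ne0$, we may choose the $q_i$ so that $\g_0\ne0$. Then $W\ne0$ by Lemma \ref{lem:bracket}(b). But the fixed field of $\Gamma^\circ$ has genus $0$, so $\Gamma^\circ$ is generated by inertia groups, and these are finite.
\end{proof}

\section{The open image theorem}\label{sec:open}

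A finite extension of $K$ affects neither the finiteness of $[A:G]$ nor the three conditions of Theorem \ref{thm:main}. We therefore assume that $P\subseteq\PP^1(K)$, so that $N_n$ is normal in $A$.

If $(f,\alpha)$ is eventually stable, then from some level on the preimage of a Galois orbit is a single orbit. Hence every Galois orbit in $f^{-n}(\alpha)$ has size $\gg d^n$. In particular, $\alpha$ is not periodic.

For a prime $\p$ of $K$, put $\deg\p=\log\#(\mathcal O_K/\p)/[K:\QQ]$ and fix an extension of $v_\p$ to $k$. For distinct $a,b\in\PP^1(k)$, put $(a,b)_\p=v_\p(a_0b_1-a_1b_0)$, using homogeneous coordinates with minimal valuation $0$. We say that $a$ and $b$ \emph{meet} at $\p$ if this number is positive. Let $h$ be the absolute logarithmic height, and let $\hat h=h+O(1)$ be the canonical height of $f$. For $z\in\PP^1(K)\setminus\{\alpha\}$ we have
\begin{equation}\label{eq:liouville}
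\sum_\p(\alpha,z)_\p\deg\p\le\hat h(z)+O(1).
\end{equation}

Let $Z_{i,n}$ be the set of primes $\p$ such that $(\alpha,q_{i,n})_\p=1$ and $\alpha$ meets no other point of $P_{n+1}$ at $\p$. We first give an unconditional sufficient condition for a large image in terms of these primes.

\begin{thm}\label{thm:sufficient}
Suppose that $(f,\alpha)$ is eventually stable and that, for $1\le i\le s$,
\begin{equation}\label{eq:manyprimes}
\sum_{\p\in Z_{i,n}}\deg\p\ge(1-o(1))\,d^n\,\hat h(q_i)\qquad(n\to\infty).
\end{equation}
Then $N_n\subseteq G$ for all large $n$.
\end{thm}

The proof rests on an upper bound for the intersection of small points with a fixed point. Let $\pi\colon X\to\PP^1$ be a finite map of smooth projective geometrically connected curves over $K$. Let $S$ be a finite set of places containing the archimedean ones. Suppose that, outside $S$, the map $f$ has good reduction and $\pi$ extends to a finite map from a smooth projective model of $X$. For $\p\notin S$, let $(y,Q)_\p$ denote the intersection multiplicity on this model, normalized by $v_\p$. For $Q\in X(K)$ and a Galois orbit $O\subset X(k)\setminus\{Q\}$, put
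\[
m(O,Q)=\sum_{\p\notin S}\sum_{y\in O}(y,Q)_\p\deg\p .
\]

\begin{lemma}\label{lem:small}
If $O_1,O_2,\dots$ are distinct Galois orbits with $\hat h(\pi(O_j))\to0$, then
\[
\limsup_{j\to\infty}\frac{m(O_j,Q)}{\#O_j}\le\frac{\hat h(\pi(Q))}{\deg\pi}.
\]
\end{lemma}

\begin{proof}
Let $\overline{\mathcal L}$ be the pullback by $\pi$ of $\mathcal O(1)$ with the canonical adelic metric of $f$. It is ample and semipositive, its self-intersection is $0$, and its height is $\hat h\circ\pi$. Give $\mathcal O(Q)$ the model metrics outside $S$ and integrable metrics at $S$. Let $\lambda_v$ be the resulting local heights for $Q$, weighted so that their sum is an absolute height.

At each place $v$, the orbits $O_j$ equidistribute to $\mu_v=c_1(\overline{\mathcal L})_v/\deg\pi$ \cite[Theorem 3.1]{Yuan}. Their heights for any integrable metrized bundle converge to its intersection number with $\overline{\mathcal L}$, divided by $\deg\pi$. Together with the formula for that number in terms of a section \cite[\S\S4, 6]{CLT}, this gives
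\[
\lim_{j\to\infty}\frac1{\#O_j}\sum_v\sum_{y\in O_j}\lambda_v(y)=\frac{\hat h(\pi(Q))}{\deg\pi}+\sum_v\int\lambda_v\,d\mu_v ,
\]
where all the integrals are finite. For $v\notin S$, the measure $\mu_v$ is the point mass attached to the special fiber, and the integral is $0$. For $v\in S$, the function $\lambda_v$ is lower semicontinuous and bounded below. So the lower limit of its averages over the $O_j$ is at least $\int\lambda_v\,d\mu_v$. Subtracting the terms with $v\in S$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sufficient}]
\emph{Step 1: the auxiliary curve.} The group $N/N_1$ lies in the finitely generated, virtually nilpotent group $\Gamma/N_1$. So it has an open normal subgroup that is a product of finitely generated pro-$p$ groups with $p\le d$. Consequently its Frattini subgroup is open. Choose $R$ so that $N\cap\St(R)$ maps into this Frattini subgroup, and put $H=\Gamma/\St(R)N_1$. Then any subgroup of $N$ that has the same image in $H$ as $N$ surjects onto $N/N_1$.

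We may enlarge $K$, since only finitely many primes ramify and \eqref{eq:manyprimes} persists. So we may assume that $H$ is the group of a Galois cover $\pi\colon X\to\PP^1$ of geometrically connected curves over $K$, with $K(X)\subseteq K(T_R)$. We may also assume that all points $Q$ over $q_1,\dots,q_s$ are rational. Their stabilizers $H_Q$ generate the image of $N$ in $H$. Put $e_i=\#H_Q$ for $Q$ over $q_i$.

Choose $S$ as for Lemma \ref{lem:small}, containing all primes of residue characteristic at most $d$. Enlarge it so that $H$ acts on the model and the points $Q$ have distinct reductions. For $\p\notin S$ we then have
\begin{equation}\label{eq:projection}
(\pi(y),q_i)_\p=e_i\sum_{\pi(Q)=q_i}(y,Q)_\p,\qquad
(\alpha,q_{i,n})_\p=\sum_{f^n(\beta)=\alpha}(\beta,q_i)_\p .
\end{equation}

\emph{Step 2: distribution of the primes.} Fix $i$. The set $Y_n=\pi^{-1}(f^{-n}(\alpha))$ has $d^n\#H$ points, and each Galois orbit $O\subseteq Y_n$ has size $\gg d^n$. For $Q$ over $q_i$, let $m^*(O,Q)$ be the part of $m(O,Q)$ that comes from $Z_{i,n}$. Since $\hat h\circ\pi=d^{-n}\hat h(\alpha)$ on $Y_n$, Lemma \ref{lem:small} gives
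\[
m^*(O,Q)\le\#O\cdot\Bigl(\frac{\hat h(q_i)}{\#H}+o(1)\Bigr)
\]
uniformly in $O$ and $Q$. These upper bounds add up to $(1+o(1))(\#H/e_i)d^n\hat h(q_i)$. On the other hand, \eqref{eq:projection} and \eqref{eq:manyprimes} give
\[
\sum_{O,Q}m^*(O,Q)=\frac{\#H}{e_i}\sum_{\p\in Z_{i,n}\setminus S}\deg\p\ge(1-o(1))\frac{\#H}{e_i}\,d^n\hat h(q_i).
\]
Each upper bound is $\gg d^n$, so for large $n$ no $m^*(O,Q)$ can vanish. After conjugating, we find that for \emph{every} $y\in Y_n$ and \emph{every} $Q$ over $q_i$, there is a prime $\fP$ of $k$, lying over some $\p\in Z_{i,n}\setminus S$, with $y\equiv Q\pmod\fP$.

\emph{Step 3: inertia.} Let $\p\notin S$, and let $I\subset\Gal(k/K)$ be the inertia group of a prime $\fP$ over $\p$. We use the following fact.
\begin{quote}
$(*)$ If $I$ fixes the vertex $x$, and $x(\alpha)$ meets no point of $P_j$ at $\fP$, then $I$ acts on the subtree above $x$ through $N_j[x]$.
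\end{quote}
Indeed, $f$ has good separable reduction, so $K(T)/K(t)$ is unramified at the generic point of the special fiber of $\PP^1$ at $\p$. By purity of the branch locus, each finite subextension of $K(T)^{N_j}/K(t)$ defines a cover that is \'etale away from the closure of $P_j$. Its fiber over $x(\alpha)$ is therefore unramified at $\fP$ over $K(x(\alpha))$. This proves $(*)$.

Now let $n$ be large and $x\in T_n$. An isomorphism $L[t]\to L[x]$ carries the generic point of $X$ to a point over $x$, which specializes to some $y\in Y_n$ over $x(\alpha)$. It also identifies $H$ with a quotient of $\Gamma[x]$. Given $Q$ over $q_i$, choose $\fP$ as in Step 2, and use $\fP$ to extend $v_\p$.

By $(*)$ at the root, $I$ acts through $N_n$, and so fixes $f^{-n}(\alpha)$ pointwise. The numbers $(\beta,q_i)_\p$ in \eqref{eq:projection} are thus nonnegative integers with sum $1$. The nonzero one belongs to $\beta=x(\alpha)$. Next, if some $\beta\in f^{-n}(\alpha)$ meets $z\in P_1$, then $\alpha$ meets $f^n(z)\in P_{n+1}$. This forces $f^n(z)=q_{i,n}$, so $z=q_i$ by \eqref{eq:tail}, and so $\beta=x(\alpha)$. By $(*)$, the image of $I$ in
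\[
N_n/N_{n+1}=\prod_{x'\in T_n}N[x']/N_1[x']
\]
lies in the single factor indexed by $x$.

The image of $I$ in $H$ consists of the deck transformations $g_\sigma$ with $\sigma y=g_\sigma y$, for $\sigma\in I$. Reducing modulo $\fP$ shows that $g_\sigma\in H_Q$. By \eqref{eq:projection} we have $(y,Q)_\p=1/e_i$, so the $I$-orbit of $y$ has at least $e_i$ elements. Hence the image of $I$ is exactly $H_Q$.

Let $i$ and $Q$ vary. By Step 1, these inertia groups generate the whole factor $N[x]/N_1[x]$. Since $x$ was arbitrary, $N_n=(G\cap N_n)N_{n+1}$ for all large $n$. Finally, $G$ is closed and $N_m\subseteq\St(m)$ for all $m$, so $N_n\subseteq G$.
\end{proof}

The two conjectures are used only to verify \eqref{eq:manyprimes}.

\begin{conj}[$abc$-Conjecture]
Given a number field $K$ and $\epsilon>0$, all $a,b,c\in K^*$ with $a+b=c$ satisfy
\[
h(a:b:c)\le(1+\epsilon)\sum\deg\p+O_{K,\epsilon}(1).
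\]
The sum is over the primes at which $a,b,c$ do not all have the same valuation.
\end{conj}

\begin{prop}[cf.\ \cite{GNT}]\label{prop:abc}
Assume the $abc$-Conjecture. The primes with $(\alpha,q_{i,n})_\p=1$ have total degree at least $(1-o(1))d^n\hat h(q_i)$.
\end{prop}

\begin{proof}
By \cite[Proposition 3.4]{GNT}, if $F\in K[z]$ is separable of degree $D\ge3$, then
\[
\sum_{v_\p(F(z))>0}\deg\p\ge(D-3)h(z)-O_F(1)
\]
for all $z\in K$ with $F(z)\ne0$. Let the roots of $F$ be the finite points of $f^{-m}(\alpha)$, and take $z=q_{i,n-m}$. It follows that the primes at which $\alpha$ meets $q_{i,n}$ have total degree at least $(1-4d^{-m})d^n\hat h(q_i)-O_m(1)$. Subtract \eqref{eq:liouville} from twice this inequality. The primes of multiplicity one then have total degree at least $(1-8d^{-m})d^n\hat h(q_i)-O_m(1)$, and $m$ is arbitrary.
\end{proof}

\begin{conj}[Vojta's Conjecture for blowups]
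Let $Y$ be the blowup of $\PP^1\times\PP^1$ along a finite reduced subscheme over a number field $K$. Let $K_Y$ be a canonical divisor, $D$ an ample divisor, and $\epsilon>0$. Then $h_{K_Y}\le\epsilon h_D+O(1)$ on the $K$-points outside some proper closed subset of $Y$.
\end{conj}

Put $\Phi=f\times f$. To handle the exceptional set we need a case of the dynamical Mordell--Lang conjecture. It is covered by Xie \cite{Xie} for polynomials, and by a preprint of Zhang \cite{Zhang} in general. We include a short proof from Section \ref{sec:generic}, which starts with the usual tower of preimage curves.

\begin{prop}\label{prop:DML}
Let $a,b\in\PP^1(K)$ wander. An irreducible curve $C$ that contains infinitely many of the points $\Phi^n(a,b)$ is periodic under $\Phi$.
\end{prop}

\begin{proof}
By the pigeonhole principle, there are irreducible curves $C_0=C,C_1,\dots$ with $\Phi(C_{j+1})=C_j$, each containing infinitely many points of the orbit. They are defined over $K$ and are neither horizontal nor vertical. By Faltings' theorem they have genus at most $1$. Write $k(C_j)=k(x_j,y_j)$, with $f(x_{j+1})=x_j$ and $f(y_{j+1})=y_j$. Put $\cF=\bigcup k(C_j)$ and $\cF_0=\bigcup k(x_j)$.

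Let $u\in\cF$ have degree $e$ over $\cF_0$. For all large $j$, the extension $k(x_j,u)/k(x_j)$ has degree $e$ and genus at most $1$, so it has at most $2e$ branch points. Apply Lemma \ref{lem:orbifold} to the Galois closure of one of these extensions, with $x_j$ in the role of $t$. It gives $e\le c(f)$. Thus $\cF/\cF_0$ is finite, and $\cF=F\cF_0$ with $F=k(C_{j_0})$ for some $j_0$.

Take $t=x_0$, and let $\xi\in\partial T$ be the end $(x_j)$. The group $U=\Gal(\bar F/F)$ acts on $T$ through an open subgroup of $\Gamma$, which contains some $N_{m_0}$. Its subgroup $U_j=\Gal(\bar F/F(y_j))$ contains $\Stab_U(\xi)$. The sets $gU_j\xi$, for $g\in U/U_j$, are therefore disjoint. So $U_j\xi$ has measure at most $[F(y_j):F]^{-1}=O(d^{-j})$.

Suppose that $m\ge m_0$ and $x_m\notin F(y_j)$. Choose $g\in U_j$ with $gx_m\ne x_m$. Then $U_j$ contains $\Stab_U(g\xi)$, whose image in $\Gamma$ contains the factor $N[x_m]$ of $N_m$. So $U_j\xi$ has measure at least $d^{-m}/r$, and hence $m\ge j-O(1)$. It follows that $[k(C_j):k(y_j)]$ is bounded. By symmetry, the $C_j$ have bounded bidegree.

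For some $B$, the curve $C$ has infinitely many $k$-points with $\hat h(x)+\hat h(y)\le B$. The same then holds for every $C_j$, with the same $B$. By Cramer's rule, the equations of the $C_j$ have bounded height. Northcott's theorem gives $C_j=C_{j'}$ for some $j\ne j'$, so $C$ is periodic.
\end{proof}

The next estimate uses the method of Silverman \cite{Silverman} and Huang \cite{Huang}.

\begin{prop}\label{prop:gcd}
Assume Vojta's Conjecture, and suppose that condition \textup{(2)} of Theorem \ref{thm:main} fails. If $a,b\in P$ wander and lie in different grand orbits, then
\[
\sum_\p\min\{(\alpha,f^n(a))_\p,\,(\alpha,f^n(b))_\p\}\deg\p=o(d^n).
\]
\end{prop}

\begin{proof}
Fix $m$. The scheme $\Phi^{-m}(\alpha,\alpha)$ is reduced because $\alpha$ is not postcritical. Blow it up, and let $E$ be the exceptional divisor. The canonical class is $E$ minus the pullback of $\mathcal O(2,2)$. So Vojta's Conjecture gives $h_E(x,y)\le3(h(x)+h(y))+O_m(1)$ outside a proper closed set $Z\subset\PP^1\times\PP^1$.

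By functoriality, the sum in question is at most $h_E(\Phi^{n-m}(a,b))+O_m(1)$. It is therefore at most $3d^{n-m}(\hat h(a)+\hat h(b))+O_m(1)$, unless $\Phi^n(a,b)\in\Phi^m(Z)$. A component of $\Phi^m(Z)$ that contains infinitely many points of the orbit is periodic, by Proposition \ref{prop:DML}, and it is not the diagonal. Hence it avoids $(\alpha,\alpha)$, and the sum is bounded on it. Since $m$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $[A:G]$ is finite. Then (3) fails, and (1) fails because $A$ is transitive on every level. In particular $\alpha$ is not periodic.

Suppose that $C$ is a curve as in (2), of period $m$. It is neither horizontal nor vertical, and we may assume it is defined over $K$. The map $\Phi^{jm}$ has degree $d^{jm}$ on the normalization of $C$. Since $\alpha$ is not postcritical, its local degrees over $(\alpha,\alpha)$ are bounded by the degree of the first projection of $C$. So the number of points of $C$ in $\Phi^{-jm}(\alpha,\alpha)$ tends to infinity, and one of these points is off the diagonal. Successive preimages of that point in $C$ define two distinct ends $\xi,\xi'$ of the tree. The fibers of the second projection of $C$ have bounded size, so the orbit of $\xi$ under $\Stab_G(\xi')$ is finite. But $\Stab_G(\xi')$ contains $N[x]$ for vertices $x$ far along $\xi$. This contradicts Proposition \ref{prop:structure}(a), so (2) fails.

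Conversely, suppose that (1) and (2) fail. We verify \eqref{eq:manyprimes}. Fix $i$ and $m\ge1$. A prime with $(\alpha,q_{i,n})_\p=1$ lies outside $Z_{i,n}$ only if $\alpha$ also meets another point $z\in P_{n+1}$. There are four cases.
\begin{itemize}
\item If $z\in P_0$, then $\p$ lies in a fixed finite set.
\item The points $z=q_{i',j}$ with $j\le n-m$ account for primes of total degree $O(d^{n-m}+n)$, by \eqref{eq:liouville}. The implied constant does not depend on $m$.
\item If $z=q_{i,n-l}$ with $0<l<m$, then either $\p$ is a prime of bad reduction or $\alpha$ meets $f^l(\alpha)\ne\alpha$. So $\p$ lies in a finite set independent of $n$.
\item The points $z=q_{i',n-l}$ with $i'\ne i$ and $0\le l<m$ account for total degree $o(d^n)$, by Proposition \ref{prop:gcd} applied to $(q_{i,l},q_{i'})$.
\end{itemize}
Since $m$ is arbitrary, Proposition \ref{prop:abc} gives \eqref{eq:manyprimes}. The last case is absent when $s=1$, which justifies Remark \ref{rem}. By Theorem \ref{thm:sufficient}, $G$ contains some $N_n$, and $\Gamma/N_n$ is virtually nilpotent.

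Choose an open subgroup $U\supseteq N_n$ of $\Gamma$ with $U/N_n$ nilpotent. This quotient is a finite product of finitely generated nilpotent pro-$\ell$ groups. A subgroup of such a group is open as soon as its image in the abelianization is open. So if $[A:G]=\infty$, the cokernel of $G\cap U\to(U/N_n)^{\ab}$ is infinite. It then surjects onto some $\ZZ_\ell$, and (3) holds.

Finally, under (2) the orbit of $(\alpha,\alpha)$ under an iterate of $\Phi$ stays in the finite intersection of the curve with the diagonal. So $\alpha$ is preperiodic. The assertion about (3) is Corollary \ref{cor:noperiodic}.
\end{proof}

\section{The criterion for polynomials}

Let $f$ be a monic non-PCF polynomial, and fix a prime $\ell$. Then $\Gamma^\circ=\Gamma$. We will compute $V$ unconditionally.

Let $\Sigma\supseteq\Sigma_\ell$ be the union of the cycles in $k$ that contain a critical point. The set $\Sigma_\ell$ is a union of cycles, and $x-f(p)=\pm\prod_{f(x')=x}(x'-p)$. So the conditions of Theorem \ref{thm:poly}, like the groups $A$, $\Gamma$ and $G$, are unchanged when $f$ is replaced by an iterate. We may thus assume that $f$ fixes $\Sigma$ pointwise, and that for each $p\in\Sigma_\ell$ we have $f=\phi\circ z^\ell\circ\psi$ with $\phi,\psi$ monic and $\psi(p)=0$.

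For $u\in k(T)^*$, let $\kappa(u)$ be the $\ell$-adic Kummer character of $u$. We regard these characters, and the elements of $V$, as germs of $\QQ_\ell$-valued characters of the absolute Galois group of $k(t)$. Functions that are multiplicatively independent modulo constants have linearly independent divisors, hence linearly independent Kummer characters. Let $\cK$ be the $\QQ_\ell$-span of the $\kappa(x-p)$ with $x\in T$ and $p\in\Sigma$. An element of $W$ vanishes on finite inertia groups, so it is a linear combination of the $\kappa(t-p)$ with $p\in\Sigma$. Hence $\cE\subseteq\cK$.

The following lemma uses a product identity of the kind found in \cite{ABCCF,HJ}.

\begin{lemma}\label{lem:roots}
If $p\in\Sigma_\ell$, then $K(T)$ contains all $\ell$-power roots of unity and all $\ell$-power roots of $t-p$. In particular $\kappa(t-p)\in W$.
\end{lemma}

\begin{proof}
Since $\phi(0)=p$, the roots $z_j$ of $\phi(z)=t$ have product $\pm(t-p)$. Choose $y_j$ with $y_j^\ell=z_j$. Then $y_j=\pm\prod_{\psi(x)=y_j}(x-p)$. Hence $t-p=\pm\prod(x-p)^\ell$, with $x$ running over a subset of $T_1$. By iteration, $t-p=\pm v_n^{\ell^n}$ with $v_n\in K(T_n)$. The polynomial $X^{\ell^n}\mp(t-p)$ is irreducible over $K(t)$, so it splits in $K(T)$. As $n$ is arbitrary, the lemma follows.
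\end{proof}

We need to understand the relations among the $\kappa(x-p)$. A generator of inertia over $\infty$ acts on each $T_n$ as a $d^n$-cycle. It identifies $\partial T$ with $\ZZ_d=\varprojlim\ZZ/d^n\ZZ$. Let $\cS$ be the space of locally constant functions $\partial T\to\QQ$, with the inner product given by Haar measure $\mu_0$. Let $1_x\in\cS$ be the indicator of the ends through $x$.

For $p\in\Sigma$, the rule $1_x\mapsto\kappa(x-p)$ defines a $\Gamma$-equivariant linear map on $\cS$. Call its kernel $\cR_p$. The finite zeros of $x-p$ lie over $t=p$, and its poles lie over $\infty$ and all have the same order. It follows that
\[
\cK=\bigoplus_{p\in\Sigma}(\cS/\cR_p)\otimes\QQ_\ell .
\]
Let $\lambda\in\QQ_\ell^\Sigma$, and let $\mu$ be a linear form on $\cS$ that kills $\cR_p$ whenever $\lambda_p\ne0$. They define a linear form on $\cK$ by
\[
\mu\otimes\lambda\colon\ \kappa(x-p)\longmapsto\mu(1_x)\lambda_p .
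\]

Let $\cD$ be the set of divisors $b$ of powers of $d$ such that the residue classes modulo $b$ form a block system for $\Gamma$. Equivalently, $b$ is the degree of a left composition factor of an iterate of $f$. The set $\cD$ is closed under gcd and lcm. Let $\cS_b\subset\cS$ be the space of functions of period $b$. Let $U_b$ be the orthogonal complement in $\cS_b$ of all the $\cS_{b'}$ with $b'\in\cD$ a proper divisor of $b$. Then $\cS=\bigoplus_{b\in\cD}U_b$, and each $U_b\otimes\mathbb C$ is spanned by characters of $\ZZ_d$.

Pakovich and Muzychuk \cite[\S3]{PM} determined the rational invariant subspaces of a permutation group that contains a full cycle. Applied at each level, their theorem says that \emph{every $\Gamma$-stable subspace of $\cS$ is a sum of some of the $U_b$.} This applies to $\cR_p$. Since $\kappa(t-p)\ne0$, the space $U_1$ of constants is not in $\cR_p$, and so $\mu_0$ kills $\cR_p$.

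\begin{lemma}\label{lem:relations}
\begin{enumerate}
\item[(a)] If $p\in\Sigma\setminus\Sigma_\ell$, then $\cR_p\otimes\mathbb C$ contains no character of $\ell$-power order.
\item[(b)] There is a nonzero $a\in\cS$, of mean zero and supported on a single $N$-orbit, that is orthogonal to $\cR_p$ for all $p\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $1<b\in\cD$, and that the lcm $b'$ of the proper divisors of $b$ in $\cD$ is smaller than $b$. Then $U_b=\cS_b\cap\cS_{b'}^\perp$. Write $f^n=\phi\circ\theta\circ\psi$ with $\deg\phi=b'$ and $\deg\theta=b/b'$. We claim that
\begin{equation}\label{eq:totally}
U_b\subseteq\cR_p\quad\Longrightarrow\quad\theta\text{ is totally ramified at }\psi(p).
\end{equation}
The classes modulo $b$ are the sets $\{x\in T_n:\psi(x)=y\}$. The product of $x-p$ over such a class is a constant times $y-\psi(p)$. If $\theta(y)=\theta(y')$, the difference of the two indicators lies in $U_b$. So if $U_b\subseteq\cR_p$, every root $y'$ of $\theta(Y)-\theta(y)$ has the form $\psi(p)+\zeta\,(y-\psi(p))$ with $\zeta\in k$. Specializing $y$ to $\psi(p)$ proves \eqref{eq:totally}.

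(a) The trivial character was excluded above. A character of order $\ell^j>1$ lies in $U_b\otimes\mathbb C$, where $b$ is the least multiple of $\ell^j$ in $\cD$. Here $\ell^j\nmid b'$, so $\ell\mid b/b'$. If $U_b\subseteq\cR_p$, then \eqref{eq:totally} shows that $\theta$ is a polynomial in $(z-\psi(p))^\ell$. This gives $p\in\Sigma_\ell$.

(b) Choose $j$ so large that the ends through any one vertex of $T_j$ lie in a single $N$-orbit. Let $\tau\ne1$ lie in an inertia group over $q_{1,j}$. By the proof of Lemma \ref{lem:product}, $\tau$ is supported above one vertex of $T_j$. Let $b\in\cD$ be minimal such that $\tau$ moves some class modulo $b$. Then $\tau$ fixes all classes modulo $b'$. So $b'<b$, and $\tau$ acts nontrivially on $U_b$.

The map $\phi\circ\theta$ is ramified over $q_{1,j}$, while $\phi$ is not. Hence $\theta$ has a finite critical point lying over $q_{1,j}$. This point is not $\psi(p)$, which lies over $p$. So the polynomial $\theta$ is not totally ramified at $\psi(p)$. By \eqref{eq:totally}, $U_b$ is orthogonal to every $\cR_p$. Any nonzero $a\in(\tau-1)U_b$ has the required properties.
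\end{proof}

\begin{prop}\label{prop:V}
The space $V$ is spanned by the $\kappa(x-p)$ with $x\in T$ and $p\in\Sigma_\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: every $\g_n$ is abelian, and $V=\cE$.} Suppose that $\g_0$ has class $c\ge2$, and let $\omega$ be a nonzero bracket form. Take $a$ as in Lemma \ref{lem:relations}(b). Choose $n$ so large that $a=\sum_{x\in T_n}a_x1_x$ and Lemma \ref{lem:bracket} applies. Part (b) of that lemma applies both to $\omega$ and to each $\omega_x$. So
\begin{equation}\label{eq:omega}
\omega=\sum_{x\in T_n}\omega_x
\end{equation}
is an identity in $\cK^{\otimes c}$. Each $\omega_x$ is the copy of a $\Gamma$-invariant element $\omega'_x\in(V_0\cap\cK)^{\otimes c}$, which depends only on the $N$-orbit of $x$. Put
\[
\Omega_x(\lambda_1,\dots,\lambda_c)=\omega'_x(\mu_0\otimes\lambda_1,\dots,\mu_0\otimes\lambda_c).
\]
The module $\cK$ is semisimple, so an invariant linear form on $V_0\cap\cK$ extends to an invariant linear form on $\cK$. The latter are exactly the forms $\mu_0\otimes\lambda$. By Lemma \ref{lem:bracket}(c), we therefore have $\Omega_{x_0}(\lambda_1,\dots,\lambda_c)\ne0$ for some $x_0$ and some $\lambda_1,\dots,\lambda_c$. After translating $a$ by $\Gamma$, we may assume that it is supported on the $N$-orbit of $x_0$.

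Evaluate \eqref{eq:omega} at
\[
(a\mu_0\otimes\lambda_1,\ a\mu_0\otimes\lambda_2,\ \mu_0\otimes\lambda_3,\ \dots,\ \mu_0\otimes\lambda_c).
\]
The elements of $V_0$ are $N$-invariant, and the $N$-average of $a$ is zero. So the first argument kills $V_0\cap\cK$, and the left side is $0$. The right side is
\[
d^{-nc}\,\Omega_{x_0}(\lambda_1,\dots,\lambda_c)\sum_xa_x^2,
\]
which is nonzero because the $a_x$ are rational. This contradiction shows that $\g_0$ is abelian. Lemma \ref{lem:bracket}(b) with $c=1$ then gives $V_0\subseteq\cE$. The same holds with $N_n$ in place of $N$, which completes Step 1.

\emph{Step 2: a boundedness principle.} By Step 1, the dual of $V$ is $\g=\varprojlim\g_n$. For $y\in\g$ and $x\in T$, let $y|_x\in\g_0[x]$ be the restriction of $y$ to $V_0[x]$. We claim that if the vectors $y|_x$, transported to $\g_0$, form a bounded set, then $y|_t=0$.

For large $m$, the image of $\St(m)$ in $\Gamma/N$ is nilpotent, and the logarithm identifies its $\ell$-Sylow subgroup with a $\Gamma$-stable lattice $\Lambda\subset\g_0$. These lattices shrink to $0$ as $m$ grows. The subgroup $\St(1)/N_1$ of $\prod_{x\in T_1}\Gamma[x]/N[x]$ has Lie algebra $\g_1$. So we can fix $m$ such that this subgroup contains $\g_1\cap\prod_x\Lambda[x]$.

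We show by induction on $n$ that if $y|_x\in\Lambda[x]$ for all $x\in T_n$, then $y|_t$ lies in $\Lambda$ and is represented by an element of $\St(m+n)$. This is clear for $n=0$. For $n>0$, the induction hypothesis in the subtree above $x\in T_1$ gives $g_x\in\St(m+n-1)[x]$ representing $y|_x\in\Lambda[x]$. The tuple $(y|_x)_{x\in T_1}$ lies in $\g_1$. By the choice of $m$, the tuple $g=(g_x)$ is congruent to an element of $\St(1)$ modulo $\prod_xN[x]=N_1$. Hence $g\in\Gamma$, and so $g\in\St(m+n)$. Its class in $\Gamma/N$ is a pro-$\ell$ element with logarithm $y|_t$. This completes the induction.

If the $y|_x$ are bounded, we can scale $y$ so that the hypothesis holds for every $n$. Then $y|_t$ is represented in every $\St(m+n)$, so $y|_t=0$.

\emph{Step 3: computation of $W$.} Let $p\in\Sigma\setminus\Sigma_\ell$, and let $\lambda$ be the indicator of $p$. Let $\mu$ be the Haar probability measure of the prime-to-$\ell$ part of $\ZZ_d$. It kills every character whose order is not a power of $\ell$. By Lemma \ref{lem:relations}(a), it kills $\cR_p$. So $\mu\otimes\lambda$ is defined on $\cK$, and it restricts to an element $y$ of the dual $\g$ of $V$.

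All the values $\mu(1_x)$ lie in $\ZZ_\ell$. Also, $V_0$ has a basis of finite linear combinations of characters $\kappa(x'-p')$. Hence the vectors $y|_x$ are bounded. By Step 2, $y$ kills $W\subseteq V_0$. That is, $\kappa(t-p)$ has coefficient zero in every element of $W$. By Lemma \ref{lem:roots}, $W$ is therefore spanned by the $\kappa(t-p)$ with $p\in\Sigma_\ell$. Since $V=\cE$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
We first show that condition (2) of Theorem \ref{thm:main} makes $\alpha$ periodic, so that it implies condition (1). This is clear for horizontal and vertical curves. Since $f$ is not PCF, every other periodic curve is, up to exchanging coordinates, the graph of a polynomial $g$ that commutes with an iterate of $f$ \cite[Theorem 6.24]{MS}. Here $g(\alpha)=\alpha$ and $g\ne z$. If $\deg g\ge2$, then $f$ and $g$ have a common iterate \cite{Ritt2}. If $\deg g=1$, then $\alpha$ is the only finite fixed point of $g$, so the iterate that commutes with $g$ fixes $\alpha$. In both cases $\alpha$ is periodic.

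It remains to translate condition (3). This says that, for some $\ell$, a nonzero element of $V$ vanishes on an open subgroup of $G\cap\Gamma$. By Proposition \ref{prop:V} we may assume that $\Sigma_\ell\ne\emptyset$. The group $G\cap\Gamma$ is the image of $\Gal(k/K')$, where $K'=K(T)\cap k$. The field $K'$ contains all $\ell$-power roots of unity, by Lemma \ref{lem:roots}. Since $f$ is monic, Puiseux expansions at $\infty$ show that $K'$ lies in the maximal cyclotomic extension $K^{\mathrm{cyc}}$ of $K$.

Let $u$ be a product as in the theorem. Then $u(\alpha)\in k^*$, because $\alpha$ is not postcritical. By Lemma \ref{lem:roots}, all $\ell$-power roots of $u$ lie in $K(T)$. So, on an open subgroup of $\Gal(k/K')$, the character $\kappa(u)$ pulls back to the Kummer character of $u(\alpha)$. If $u$ is nonconstant and $u(\alpha)$ is a root of unity, then $\kappa(u)\ne0$ and its pullback vanishes. So (3) holds.

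Conversely, assume (3). By Proposition \ref{prop:V}, the character in question is $\sum c_j\kappa(u_j)$, where the $u_j$ are products as in the theorem, multiplicatively independent modulo constants. Multiplicatively independent algebraic numbers have linearly independent Kummer characters on every sufficiently small open subgroup of $\Gal(k/K^{\mathrm{cyc}})$; see \cite{Ribet}. So the numbers $u_j(\alpha)$ are multiplicatively dependent. A relation among them gives a nonconstant $u$ with $u(\alpha)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:clean}]
Case (3) follows from Theorem \ref{thm:main}, and case (2) from Theorem \ref{thm:poly}. In case (1) we show that every $\Sigma_\ell$ is empty. Suppose that $f^n=\phi\circ z^\ell\circ\psi$, with $\psi(p)=0$ and $p$ periodic. By Ritt's first theorem \cite{Ritt1}, $\ell=d$ and $\deg\psi=d^j$ for some $j$. A polynomial has at most one right factor of each degree, up to linear maps. So $\psi$ and $z^\ell\circ\psi$ agree with $f^j$ and $f^{j+1}$ up to linear maps on the left. The only finite critical point of $f$ is then the periodic point $f^j(p)$, and $f$ is PCF, a contradiction.
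\end{proof}

\section{Examples}

\subsection{Quadratic and cubic polynomials}\label{sec:cubic}

Let $f$ be a non-PCF polynomial of degree $2$ or $3$. In the cubic case, suppose that $f^n(\gamma_1)\ne f^n(\gamma_2)$ for all $n\ge0$. We can label the finite critical points so that $\gamma_1$ wanders and, in the cubic case, $f^n(\gamma_1)\ne f^m(\gamma_2)$ whenever $m\le n$. Inertia over $f^n(\gamma_1)$ then fixes $T_{n-1}$ and acts on $T_n$ as a single transposition. So $\Gamma$ acts on $T_1$ as $S_d$, and the conjugates of these transpositions generate $S_d^{T_{n-1}}$ at each level. Hence $A=\Aut(T)$, and Corollary \ref{cor:clean} recovers the finite index assertions of Theorem \ref{thm:old}.

The other non-PCF cubics are unicritical or have colliding critical points. For them, Corollary \ref{cor:clean} and Remark \ref{rem} give an open image theorem from the $abc$-Conjecture alone. For example, let
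\[
f=z^3+9z+\sqrt{33},\qquad K=\QQ(\sqrt{33}).
\]
Both critical points $\pm\sqrt{-3}$ are sent by $f^2$ to $-281\sqrt{33}$, which escapes to infinity. Every $f^n$ is Eisenstein at the prime over $3$. Thus $G(f,0)$ has infinite index in $\Aut(T)$, and the $abc$-Conjecture implies that it has finite index in $A$.

\subsection{A family of quartics with infinite index}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Positive integers increase strictly under $f=z^4+cz^2$. Both $\alpha=-1$ and the critical value $-c^2/4$ map to positive integers. So $\alpha$ wanders and $f$ is not PCF. We have
\[
f^n(z+1)+1\equiv(z+1)^{4^n}+1\pmod 4,
\]
so this polynomial is Eisenstein at $2$. Hence $f^n(z)-\alpha$ is irreducible, and in particular $\alpha$ is not postcritical.

Let $g$ be a nonconstant rational map that commutes with $f^n$. Suppose that $\deg g\ge2$ and $g^i(\alpha)=g^j(\alpha)$ with $i\ne j$. Then $f^n$ preserves the finite set of solutions of $g^i(z)=g^j(z)$, which is impossible since $\alpha$ wanders under $f$. If $\deg g=1$, then $g$ fixes $\infty$, the only exceptional point of $f$, so $g=\zeta z+b$. With $D=4^n$, we have $f^n=z^D+4^{n-1}cz^{D-2}+\cdots$. Comparing the three top coefficients of $g\circ f^n$ and $f^n\circ g$ gives $b=0$ and $\zeta^{D-1}=\zeta^{D-3}=1$. So $g$ is the identity.

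Finally, $f=(z^2+cz)\circ z^2$ fixes $0$, so $0\in\Sigma_2$. The function $u=t$ has $u(\alpha)=-1$. The unconditional direction of Theorem \ref{thm:poly} gives $[A:G]=\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCCF} F. Ahmad, R. L. Benedetto, J. Cain, G. Carroll and L. Fang, \emph{The arithmetic basilica: a quadratic PCF arboreal Galois group}, J. Number Theory 238 (2022).

\bibitem{BDN} R. L. Benedetto, W. DeGroot, X. Ni, J. Seid, A. Wei and S. Winton, \emph{Arboreal Galois groups for cubic polynomials with colliding critical points}, J. Number Theory (2025).

\bibitem{BD} R. L. Benedetto and A. Dietrich, \emph{Arboreal Galois groups for quadratic rational functions with colliding critical points}, Math. Z. (2024).

\bibitem{BDGHT} A. Bridy, J. R. Doyle, D. Ghioca, L.-C. Hsia and T. J. Tucker, \emph{A question for iterated Galois groups in arithmetic dynamics}, Canad. Math. Bull. 64 (2021); arXiv:1910.02828.

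\bibitem{BDGHT2} A. Bridy, J. R. Doyle, D. Ghioca, L.-C. Hsia and T. J. Tucker, \emph{Finite index theorems for iterated Galois groups of unicritical polynomials}, Trans. Amer. Math. Soc. 374 (2021); arXiv:1810.00990.

\bibitem{BT} A. Bridy and T. J. Tucker, \emph{Finite index theorems for iterated Galois groups of cubic polynomials}, Math. Ann. 373 (2019); arXiv:1710.02257.

\bibitem{CLT} A. Chambert-Loir and A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).

\bibitem{GNT} C. Gratton, K. Nguyen and T. J. Tucker, \emph{$ABC$ implies primitive prime divisors in arithmetic dynamics}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem{HJ} S. Hamblen and R. Jones, \emph{Roots of unity and higher ramification in iterated extensions}, Proc. Amer. Math. Soc. (2024).

\bibitem{Huang} K. Huang, \emph{Generalized greatest common divisors for orbits under rational functions}, Monatsh. Math. 191 (2020).

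\bibitem{Jones} R. Jones, \emph{Galois representations from pre-image trees: an arboreal survey}, Publ. Math. Besan\c con (2013); arXiv:1402.6018.

\bibitem{JL} R. Jones and A. Levy, \emph{Eventually stable rational functions}, Int. J. Number Theory 13 (2017).

\bibitem{Juul} J. Juul, \emph{Rational functions with large iterated monodromy groups}, arXiv:2612.27707.

\bibitem{JKLMTW} J. Juul, H. Krieger, N. Looper, M. Manes, B. Thompson and L. Walton, \emph{Arboreal representations for rational maps with few critical points}, in Research Directions in Number Theory: Women in Numbers IV, Springer, 2019; arXiv:1804.06053.

\bibitem{MS} A. Medvedev and T. Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. 179 (2014).

\bibitem{PM} F. Pakovich and M. Muzychuk, \emph{Solution of the polynomial moment problem}, Proc. Lond. Math. Soc. 99 (2009); arXiv:0710.4085.

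\bibitem{Peng} W. Peng, \emph{Unbounded section indices and stabilizer abelianizations in iterated monodromy}, arXiv:2612.23677.

\bibitem{Pink} R. Pink, \emph{Profinite iterated monodromy groups arising from quadratic morphisms with infinite postcritical orbits}, arXiv:1309.5804.

\bibitem{Ribet} K. Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. 46 (1979).

\bibitem{Ritt1} J. F. Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. 23 (1922).

\bibitem{Ritt2} J. F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. 25 (1923).

\bibitem{Silverman} J. H. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005).

\bibitem{TZ} T. J. Tucker and Z. Zhu, \emph{A counterexample to the eventual stability conjecture}, arXiv:2610.28688.

\bibitem{Xie} J. Xie, \emph{The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque 394 (2017).

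\bibitem{Yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem{Zhang} Y. Zhang, \emph{On dynamical Mordell--Lang conjecture for split map}, arXiv:2609.07419.

\bibitem{Zhu} Z. Zhu, \emph{Finite-type geometric iterated monodromy for polynomials with wandering critical points}, arXiv:2612.14364.

\end{thebibliography}

\end{document}
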